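\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Lat}{\mathrm{Lat}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\BE}{\mathbb E}
\newcommand{\BF}{\mathbb F}
\newcommand{\BL}{\mathbb L}
\newcommand{\BV}{\mathbb V}
\newcommand{\BX}{\mathbb X}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
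\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\SV}{\mathscr V}
\newcommand{\SX}{\mathscr X}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A local proof of the twisted AFL]{Horizontal CM cycles and a local proof of the twisted arithmetic fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
We give a purely local proof of Z.~Zhang's twisted arithmetic fundamental lemma, in every rank and over every $p$-adic field with $p$ odd. First, we compute the multiplicity of a Kudla--Rapoport divisor at a CM point of arbitrary conductor, by reading it off a Lubin--Tate group. Second, we deduce that the two sides of the lemma satisfy the same functional equation. Induction on the rank and an elementary uncertainty principle then finish the proof.
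\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Arithmetic fundamental lemmas and local methods}

An arithmetic fundamental lemma (AFL) equates two local quantities: the derivative of an orbital integral, and an intersection number on a Rapoport--Zink space. The original AFL was conjectured by W.~Zhang \cite{WZ12} and proved in \cite{WZ21,MZ,ZZ21} by passing to Shimura varieties. Z.~Zhang \cite{ZZ24} formulated a twisted AFL, motivated by Asai $L$-functions, and proved it along the same global route.

Two neighbouring identities have local proofs by Fourier analysis. These are the Jacquet--Rallis fundamental lemma (Beuzart-Plessis \cite{BP}) and the Kudla--Rapoport conjecture (Li--Zhang \cite{LZ}). In this paper we give such a proof of the twisted AFL.

\subsection{The twisted arithmetic fundamental lemma}

Let $p$ be odd, and let $F/F_0$ be an unramified quadratic extension of $p$-adic fields. Let $O$ be the ring of integers of $F_0$, with residue field $\BF_q$. Let $n\ge1$.

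\begin{itemize}
\item (Geometric side) Let $\CN\subset\CN^\GL$ be the unitary and general linear Rapoport--Zink spaces of signature $(n-1,1)$. Let $\BV$ be the non-split hermitian space of dimension $n$. To $g\in\GL(\BV)/\U(\BV)$ we attach the self-adjoint operator $A=gg^*$. For $u\in\BV$, the element $(g,u)$ is regular semi-simple if $u,Au,\dots,A^{n-1}u$ is a basis. With $\CZ(u)\subset\CN$ the Kudla--Rapoport divisor, we then put
\[
\Int(g,u)=(g\CN\cap^\BL_{\CN^\GL}\CN)\cap^\BL_\CN\CZ(u)=\chi\bigl(\CN^\GL,\CO_{g\CN}\otimes^\BL\CO_{\CZ(u)}\bigr).
\]
\item (Analytic side) A triple $(\gamma,u_1,u_2)\in\GL_n(F_0)\times F_0^n\times(F_0^n)^*$ matches $(g,u)$ if $\gamma$ and $A$ have the same characteristic polynomial and $u_2\gamma^iu_1=(A^iu,u)$ for all $i$. Let $\Phi'$ be the indicator function of $\GL_n(O)\times O^n\times(O^n)^*$. With $v$ the valuation of $F_0$ and $\vol(\GL_n(O))=1$, put
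\[
\Orb(\gamma,u_1,u_2;s)=\omega\int_{\GL_n(F_0)}\Phi'(h^{-1}\gamma h,h^{-1}u_1,u_2h)\,(-q^{-s})^{v(\det h)}\,dh,
\]
where $\omega=(-1)^{v(\det(u_1,\gamma u_1,\dots,\gamma^{n-1}u_1))}$.
\end{itemize}

\begin{theorem}[Twisted AFL \cite{ZZ24}, see Theorem \ref{thm:lattice}]\label{thm:main}
If $(g,u)$ is regular semi-simple and $(\gamma,u_1,u_2)$ matches it, then
\[
\frac{d}{ds}\Big|_{s=0}\Orb(\gamma,u_1,u_2;s)=-\Int(g,u)\log q.
\]
\end{theorem}

\subsection{Horizontal cycles and the method of proof}

We fix $A$ and let $u$ vary. By induction on $n$, the two sides agree unless $v((u,u))>0$. A function with such a support vanishes if it satisfies a functional equation under the Fourier transform. So the task is to transform both sides.

On the analytic side this is a change of variables. On the geometric side, the twisted fixed cycle $g\CN\cap^\BL\CN$ consists of vertical curves and of horizontal CM points. The vertical curves were treated by Li--Zhang. Our new ingredient handles the CM points, whose endomorphism orders can be arbitrarily far from maximal. The notation is that of \S\ref{ss:notation} and \S\ref{ss:CM}.

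\begin{theorem}[Theorem \ref{thm:CM}]
Let $x$ be a CM point of $\CN$ with Tate lattice $T\subset V_1\oplus V_2$. For $u=u_1+u_2\in\BV_1\oplus V_2=\BV$ with $u_1\ne0$, a local equation of $\CZ(u)$ has at $x$ the valuation
\[
v(\pi)\,\frac{Q}{Q+1}\sum_{0\le k\le\nu(u_1)}Q^k\,\vol\{y\in V_1:\nu(y)\ge k,\ y+u_2\in T\}.
\]
\end{theorem}

This formula replaces the whole global part of \cite{ZZ24}. We need no Shimura varieties, uniformization, Green functions, modularity of generating series or trace formulas. We also need no mirabolic cycles and no local constancy theorem for intersection numbers. No case of the untwisted AFL is assumed, and the ordinary fundamental lemma comes out of the same induction.

Besides the standard theory of Rapoport--Zink spaces and Riemann--Roch, we quote four local results, each stated where it is used:
\begin{itemize}
\item the theorem of Li--Zhang on vertical curves \cite{LZ};
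\item the description of $p$-divisible groups over an algebraically closed $p$-adic field's ring of integers \cite{SW};
\item the constancy of isoclinic $p$-divisible groups up to isogeny \cite{OZ};
\item the existence of $p$-divisible groups with a given CM type \cite{CCO}.
\end{itemize}

\subsection{Relation to earlier work}

The use of the Fourier transform in $u$, together with induction at vectors of unit length, is due to W.~Zhang \cite{WZ21}. Its local form is due to Beuzart-Plessis \cite{BP}. The separation into vertical and horizontal parts, and the indexing of the latter by Tate lattices, follow Li--Zhang \cite{LZ}. The lattice counts and the block matrix reduction in Section \ref{s:induction} are variants of those in \cite{RTZ,Mih17,Mih22,ZZ24}.

For maximal orders, the multiplicities in Theorem \ref{thm:CM} were computed by Howard \cite{How}. For quasi-canonical liftings they go back to Gross \cite{Gro} and Kudla--Rapoport \cite[Proposition 8.4]{KR}. Q.~Li \cite{Li} found an integral formula of a similar kind on Lubin--Tate spaces. The formal group of extensions used in Section \ref{s:CM} is familiar from Serre--Tate theory, see \cite{Moo}. We know of no earlier source for Theorem \ref{thm:CM}, or for a local proof of Theorem \ref{thm:main}.

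The paper is organized as follows. Section \ref{s:RZ} collects the geometric background, and Section \ref{s:induction} sets up the induction. In Section \ref{s:CM} we prove the formula for CM points. In Section \ref{s:decomp} we decompose the twisted fixed cycle. In Section \ref{s:proof} we compare functional equations and conclude.

\subsection{Notations and conventions}\label{ss:notation}

\begin{itemize}
\item Let $\varpi$ be a uniformizer of $F_0$. Let $\breve F\supset F$ be the completed maximal unramified extension, with ring of integers $\breve O$ and residue field $\BF$. Let $C$ be a completed algebraic closure of $\breve F$, with $v(\varpi)=1$. The letter $K$ denotes a finite extension of $\breve F$ in $C$.
\item For an $F/F_0$-hermitian space $W$, put $\epsilon(W)=1$ if $W$ is split, that is, contains a self-dual lattice. Otherwise put $\epsilon(W)=-1$. We write $u^*=(\,\cdot\,,u)$.
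\item Fix a character $\psi$ of $F_0$ with conductor $O$. The Fourier transform on $W$ has kernel $\psi(\tr_{F/F_0}(y,y'))$, and $W$ carries the self-dual measure.
\item For an \'etale $F_0$-algebra $E_0$, put $E=E_0\otimes_{F_0}F$, and let $E^1$ be the kernel of the norm $E^\times\to E_0^\times$. A \emph{hermitian line} is a free $E$-module $W$ of rank one with a non-degenerate $E/E_0$-hermitian form $\langle\ ,\ \rangle$. It is a hermitian space over $F$ for the form $\tr_{E/F}\langle\ ,\ \rangle$.
\item Suppose that $E_0$ is a field, with uniformizer $\pi$, normalized valuation $\ord$, residue field $\BF_Q$, and different $\mathfrak d$ over $F_0$. On a hermitian line put $\nu(y)=\ord\langle y,y\rangle+\ord\mathfrak d$. If $E=E_0\times E_0$, there is one hermitian line up to isomorphism. If $E$ is a field (the \emph{inert} case), there are two, and $\epsilon(W)=(-1)^{\nu(y)}$ for $y\neq0$. In that case the lattices $W^k=\{y:\nu(y)\ge k\}$ satisfy
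\begin{equation}\label{eq:chain}
(W^k)^\vee=W^{-1-k},\qquad
\vol(W^k)=\begin{cases}Q^{-k}&\text{if }(-1)^k=\epsilon(W),\\ Q^{-k-1}&\text{otherwise.}\end{cases}
\end{equation}
\end{itemize}

\section{Special cycles on Rapoport--Zink spaces}\label{s:RZ}

In this section we recall the spaces and cycles, and we describe derived intersections through normal cones. Heights, duals, Dieudonn\'e modules and Grothendieck--Messing theory for strict $O$-modules are taken relative to $O$, see \cite{ACZ,Mih22}.

\subsection{The spaces and their normal bundles}\label{ss:RZ}

Let $X$ be a strict formal $O$-module with an action of $O_F$. Its covariant de Rham module, Hodge filtration and Lie algebra each split into two parts. We use the index $0$ where $O_F$ acts through the structure map, and $1$ where it acts through the conjugate. The signature of $X$ is the pair of ranks of $\Lie_0X$ and $\Lie_1X$.

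Fix principally polarized supersingular objects $\BX$ and $\BE$ over $\BF$, of signatures $(n-1,1)$ and $(1,0)$. Let $\CE$ be the canonical lift of $\BE$. Then $\BV=\Hom_{O_F}(\BE,\BX)[1/p]$. The space $\CN^\GL=\CN_n^\GL$ classifies $X$ of signature $(n-1,1)$ with an $O_F$-linear quasi-isogeny $\rho$ to $\BX$ modulo $\varpi$. We allow $\rho$ to have any height, so that all of $\GL(\BV)$ acts. The space $\CN=\CN_n$ is the locus where $\rho^*\lambda_\BX$ lifts to a principal polarization, and it lies in the part of height zero. The two spaces are formally smooth over $\breve O$, of relative dimensions $2n-2$ and $n-1$.

The tangent bundle of $\CN^\GL$ is $\mathcal Hom(\Fil_0X,\Lie_0X)\oplus\mathcal Hom(\Fil_1X,\Lie_1X)$. A principal polarization survives a first order deformation exactly when $\Fil_1=\Fil_0^\perp$. So the tangent bundle of $g\CN$ is a graph over the first summand, and for every $g$ the normal bundle of $g\CN$ is
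\[
\CT=\CT_n=\mathcal Hom(\Fil_1X,\Lie_1X).
\]

For $u\ne0$, the locus $\CZ(u)\subset\CN$ where $u$ lifts to a homomorphism $\CE\to X$ is a relative Cartier divisor \cite[Proposition 3.5]{KR}. In its first order neighbourhood it is cut out by the obstruction to lifting $u$. Hence its normal bundle is
\[
\CL=\mathcal Hom(\Fil_1\CE,\Lie_1X).
\]
The intersection of the $\CZ(u)$ over a basis of $\BV$ is a proper scheme \cite[Lemma 2.10.1]{LZ}.

\subsection{Vertical curves}

For $x\in\CN(\BF)$ put $\Lambda_x=\Hom_{O_F}(\BE,X_x)\subset\BV$. This is a \emph{vertex lattice}: $\Lambda_x\subset\Lambda_x^\vee\subset\varpi^{-1}\Lambda_x$. For each vertex lattice $\Lambda$, the points with $\Lambda_x\supset\Lambda$ form a smooth projective variety $\mathcal V(\Lambda)$. These varieties form a locally finite covering of $\CN_\red$ \cite{VW,KR}.

\begin{theorem}[Li--Zhang]\label{thm:vertical}
Let $D\subset\CN_\red$ be an integral projective curve. The function $u\mapsto\deg\CO(\CZ(u))|_D$ extends to a Schwartz function $\phi$ on $\BV$, and $\wh\phi=-\phi$.
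\end{theorem}

When $D$ is a one-dimensional $\mathcal V(\Lambda)$, this is \cite[Lemmas 6.2.1 and 6.3.1]{LZ}. By \cite[Theorem 5.3.2]{LZ}, every curve in a larger $\mathcal V(\Lambda)$ is homologically, hence numerically, a linear combination of those.

\subsection{Derived intersections and normal cones}

\begin{proposition}\label{prop:cone}
Let $\CX,\CY$ be closed formal subschemes of a locally noetherian formal scheme over $\breve O$. Assume that $\CY$ is regularly immersed, with conormal bundle $\CC$. Let $I\subset\CO_\CX$ be the ideal of $Z=\CX\cap\CY$.
\begin{enumerate}
\item On each quasi-compact open subset of $Z$, the complex $\CO_\CX\otimes^\BL\CO_\CY$ has the same class in $K_0'$ as the Koszul complex $\wedge^\bullet\CC\otimes\gr_I\CO_\CX$.
\item If $Z$ is a proper scheme, then $\chi(\CO_\CX\otimes^\BL\CO_\CY)$ depends only on $Z\subset\CX$ and on the isomorphism class of $\CC|_Z$.
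\end{enumerate}
\end{proposition}

\begin{proof}
We use Serre's argument \cite[Chapter IV.A]{Ser}. Let $J$ be the ideal of $\CY$. Locally, take a Koszul resolution $P_\bullet$ of $\CO_\CY$, and filter $P_i$ by the submodules $J^{j-i}P_i$. The associated graded complex is a free resolution of $\CO_\CY$ over $\Sym\CC$. So any two such $P_\bullet$ are related by a filtered homotopy equivalence, unique up to filtered homotopy. The spectral sequences of the filtered complexes $P_\bullet\otimes\CO_\CX$ therefore glue.

They start from the homology of $\wedge^\bullet\CC\otimes\gr_I\CO_\CX$. This is coherent on $Z$, so it lies in finitely many degrees over a quasi-compact open set. They converge to the Tor sheaves by the Artin--Rees lemma. This proves (1). In (2), the Euler characteristic is therefore
\[
\sum_{i+j\le N}(-1)^i\chi(Z,\wedge^i\CC\otimes I^j/I^{j+1})\qquad(N\gg0).\qedhere
\]
\end{proof}

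\section{Lattice counts and arithmetic induction}\label{s:induction}

In this section we restate the theorem in terms of lattices and carry out the inductive step.

\subsection{Pairs and their invariants}

Call an operator \emph{unimodular} if its characteristic polynomial is integral with unit constant term. By definition, $g\CN\cap\CN$ is the locus $Z(A)\subset\CN$ where $A=gg^*$ lifts to an automorphism of $X$. If $A$ is not unimodular, then $A$ and $\gamma$ stabilize no lattice, and both sides of Theorem \ref{thm:main} vanish. If $A$ is unimodular, then $A^{-1}\in O[A]$, so $Z(A)$ is the locus where $A$ lifts to an endomorphism. Put $Z(A,u)=Z(A)\cap\CZ(u)$. It lies in every $\CZ(A^iu)$, so it is a proper scheme when $u$ is a cyclic vector.

\begin{definition}
A \emph{pair} $(A,u)$ of rank $n$ consists of a unimodular self-adjoint operator $A$ on an $n$-dimensional hermitian space $W$, split or not, and a cyclic vector $u$ for $A$.
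\end{definition}

The form is $F_0$-valued and symmetric on $W_0=F_0[A]u$. Put $L=O[A]u$. Let $\Lat$ be the finite set of $A$-stable $O$-lattices $\Lambda\subset W_0$ with $u\in\Lambda\cap\Lambda^\vee$, and let $\ell(\Lambda)$ be the length of $\Lambda/L$. We attach five invariants to a pair:
\begin{itemize}
\item the sums $S_0=\sum_{\Lambda\in\Lat}(-1)^{\ell(\Lambda)}$ and $S_1=\sum_{\Lambda\in\Lat}(-1)^{\ell(\Lambda)}\ell(\Lambda)$;
\item the number $U$ of self-dual $A$-stable $O_F$-lattices in $W$ that contain $u$;
\item the valuation $\val$ of the Gram determinant of $L$;
\item the number $\Int$, which is $0$ if $W$ is split, and is $\Int(g,u)$ if $W=\BV$ and $A=gg^*$.
\end{itemize}
Such a $g$ exists because $\det A$ is a unit.

\begin{theorem}\label{thm:lattice}
For every pair, $S_0=U$ and $S_1+\Int=\frac12\val\cdot U$.
\end{theorem}

This implies Theorem \ref{thm:main}. Indeed, matching identifies $(F_0^n,\gamma,u_1,u_2)$ with $(W_0,A,u,u^*)$. Putting $\Lambda=hO^n$ gives
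\[
\Orb(\gamma,u_1,u_2;s)=q^{as}\sum_{\Lambda\in\Lat}(-q^s)^{\ell(\Lambda)}
\]
for an integer $a$. For $W=\BV$ we have $U=0$. So $S_0=0$, and the derivative at $s=0$ is $S_1\log q=-\Int\cdot\log q$.

\subsection{Perturbation and reduction of the rank}

Call a pair \emph{integral} if $L\subset L^\vee$. For any other pair, $S_0$, $S_1$ and $U$ vanish. So does $\Int$, because $L\subset\Lambda_x$ for $x\in Z(A,u)(\BF)$. Thus only integral pairs matter.

\begin{proposition}\label{prop:perturb}
Let $(A,u)$ be an integral pair, and let $c\in O$ be such that $1+c(A^{-1}u,u)$ is a unit. Put $A_c=A+c\,uu^*$. Then $(A_c,u)$ is an integral pair with the same five invariants. The characteristic polynomial of $A_c$ is separable for all but finitely many $c$.
\end{proposition}

\begin{proof}
The operator $A_c$ preserves $L$, and $\det A_c=(1+c(A^{-1}u,u))\det A$. The vectors $A_c^iu$, $0\le i<n$, differ from the $A^iu$ by an integral unitriangular matrix. So $(A_c,u)$ is a pair with the same lattice $L$.

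The operator $uu^*$ preserves every lattice with $u\in\Lambda\cap\Lambda^\vee$, so $\Lat$ and $U$ do not change. It lifts to an endomorphism over $\CZ(u)$, so $Z(A_c,u)=Z(A,u)$. The normal bundle $\CT$ does not depend on $g$. Hence $\Int$ does not change, by Proposition \ref{prop:cone}(2) with $\CX=\CZ(u)$.

Let $P$ be the characteristic polynomial of $A$. That of $A_c$ is $P-cP_1$, where $P_1/P=\sum_{i\ge0}(A^iu,u)z^{-i-1}$. The Hankel matrix $((A^{i+j}u,u))_{0\le i,j<n}$ is invertible, so $P$ and $P_1$ are coprime. Thus $P-cP_1$ is separable unless $c$ is a critical value of $P/P_1$.
\end{proof}

\begin{proposition}\label{prop:induction}
Assume that $n=1$, or that Theorem \ref{thm:lattice} holds in rank $n-1$. Then it holds for every pair of rank $n$ with $(u,u)\notin\varpi O$.
\end{proposition}

\begin{proof}
We may assume that the pair is integral and, after scaling $u$ by a unit, that $(u,u)=1$. If $n=1$, then $S_0=U=1$ and $S_1=\val=\Int=0$.

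Let $n>1$. Since $q\ge3$, there is $c\in O$ such that $1+c(A^{-1}u,u)$ and $(Au,u)+c$ are both units. By Proposition \ref{prop:perturb} we may therefore assume that $d=(Au,u)$ is a unit. Write $W=W^\flat\oplus Fu$ as an orthogonal sum, and put
\[
A=\begin{pmatrix}B&u^\flat\\ u^{\flat*}&d\end{pmatrix},\qquad A^\flat=B-d^{-1}u^\flat u^{\flat*}.
\]
Then $\det A=d\det A^\flat$. A lattice with $u\in\Lambda\cap\Lambda^\vee$ has the form $\Lambda^\flat\oplus Ou$. It is $A$-stable if and only if $u^\flat\in\Lambda^\flat\cap\Lambda^{\flat\vee}$ and $\Lambda^\flat$ is $A^\flat$-stable. The same holds for $O_F$-lattices. Applied to $L$, this shows that $A^\flat$ is unimodular and that $L=O[A^\flat]u^\flat\oplus Ou$. So $(A^\flat,u^\flat)$ is a pair with the same $S_0$, $S_1$, $U$ and $\val$. Also $\epsilon(W^\flat)=\epsilon(W)$.

It remains to compare $\Int$ when $W=\BV$. The idempotent $uu^*$ identifies $\CZ(u)$ with $\CN_{n-1}$, through $X=X^\flat\times\CE$. The block form of $A$ gives $Z(A,u)=Z(A^\flat,u^\flat)$, and $\CT_n$ restricts to $\CT_{n-1}\oplus\CL$. Write $A^\flat=g^\flat g^{\flat*}$. Then $\Int(g^\flat,u^\flat)$ is the intersection number of the diagonal $\CN_{n-1}$ with $g^\flat\CN_{n-1}\times\CZ(u^\flat)$ inside $\CN_{n-1}^\GL\times\CN_{n-1}$. The latter subscheme also has normal bundle $\CT_{n-1}\oplus\CL$. Proposition \ref{prop:cone}(2) with $\CX=\CN_{n-1}$ gives $\Int(g,u)=\Int(g^\flat,u^\flat)$.
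\end{proof}

\section{Kudla--Rapoport divisors at CM points}\label{s:CM}

In this section we fix $x\in\CN(O_K)$, with formal $O$-module $X$. We write $\Lambda_x$ for the vertex lattice of its reduction. Let $\Int_x(u)\in[0,\infty]$ be the valuation at $x$ of a local equation of $\CZ(u)$. We express this number through a one-dimensional $p$-divisible group, and then compute it at CM points.

\subsection{A one-dimensional $p$-divisible group}\label{ss:Y}

For a $p$-divisible group $H$ over $O_C$, let $H^\rig$ be its generic fibre and put $\wt H=\varprojlim_pH(O_C)$. Let $\SX$ be the Fargues--Fontaine curve over $\mathbb Q_p$, with its point $\infty$ of residue field $C$. We use two facts from \cite[Theorem 5.2.1 and \S5.1]{SW}.

\begin{enumerate}
\item The functor $H\mapsto(T_pH,\ \Lie H\otimes C\subset T_pH\otimes C(-1))$ is an equivalence onto the category of all finite free $\mathbb Z_p$-modules with such a subspace.
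\item There is a vector bundle $\SV(H)$ on $\SX$ with space of sections $\wt H$. It is functorial for quasi-homomorphisms modulo $p$. It sits in a natural exact sequence
\[
0\to T_pH\otimes\CO_\SX\to\SV(H)\to i_{\infty*}(\Lie H\otimes C)\to0,
\]
whose last map induces the logarithm on sections.
\end{enumerate}

The polarizations make $T=\Hom_{O_F}(T_p\CE,T_pX)$ a self-dual lattice in the hermitian space $V=T[1/p]$. Fix an $O_F$-generator $t$ of $T_p\CE$, so that $T_pX=Tt$.

\begin{definition}
Let $Y$ be the one-dimensional $p$-divisible group over $O_C$ that corresponds to $(T_pX,\Lie_1X\otimes C)$. Let $Y^\circ$ be its connected part.
\end{definition}

By Cartier duality, $X$ and $Y$ both map to $H=T_pX(-1)\otimes\mu_{p^\infty}$, inducing the identity on Tate modules. The logarithm of a $p$-divisible group is an \'etale covering of its Lie algebra, with the torsion points as kernel. So $X^\rig$ and $Y^\rig$ are the inverse images of their Lie algebras in $H^\rig$. By (2), the same holds for the vector bundles. We obtain compatible inclusions
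\[
Y^\rig=\log^{-1}(\Lie_1X\otimes C)\subset X^\rig,\qquad \SV(Y)\subset\SV(X).
\]

For a $p$-adic field $E$, the points of $\SX_E=\SX\otimes E$ above $\infty$ are indexed by the embeddings $\sigma:E\to C$. We call them $\infty_\sigma$. By (2), $\SV(\CE)$ is a line bundle on $\SX_F$, and its section $t$ has divisor $\infty_{\mathrm{id}}$. The framing gives $\SV(X)=\BV\otimes_F\SV(\CE)$. So the sections $u(t)\in\wt X$, for $u\in\BV$, vanish at $\infty_{\mathrm{id}}$ and generate all other fibres.

Let $P_u\in X(O_C)$ be the image of $u(t)$. We have just seen that the vectors $\log P_u$ lie in $\Lie_1X\otimes C$ and span it. In particular $P_u\in Y(O_C)$. Identify $Y^\circ(O_C)$ with the maximal ideal of $O_C$ by a coordinate, and put
\[
h_x(u)=\begin{cases}v(P_u)&\text{if }P_u\in Y^\circ(O_C),\\0&\text{otherwise.}\end{cases}
\]

\subsection{Comparison with the local equation}

\begin{proposition}\label{prop:compare}
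There is a constant $r\ge0$ such that
\begin{enumerate}
\item $\Int_x=\max(0,h_x-r)$, and in particular $\Lambda_x=\{h_x>r\}$;
\item $h_x\ge r$ on $\Lambda_x^\vee$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the group of extensions.}
Let $B$ be an $O_K$-algebra in which $\varpi$ is nilpotent. Consider extensions $0\to X_B\to H\to\CE_B\to0$ of strict formal $O$-modules with $O_F$-action, together with an $O_F$-linear quasi-homomorphism $\theta:\CE_B\to H$ that splits the projection. Their isomorphism classes form an $O_F$-module $\CG(B)$ under Baer sum. We extend $\CG$ to adic rings by taking limits. A class is zero if and only if $\theta$ is a homomorphism. Each $u\in\BV$ defines
\[
a_u=(X\times\CE,\ \theta=(u,1))\in\CG(O_K),
\]
and $a_u$ vanishes modulo an ideal exactly when $u$ lifts modulo that ideal.

Along a square-zero ideal $\mathfrak a$, the map $\theta$ lifts uniquely. Lifts of the extension correspond to $O_F$-stable lifts of $\Fil H$ that contain $\Fil X$ and map onto $\Fil\CE$. These exist, and they form a torsor under $\Hom(\Fil_1\CE,\Lie_1X)\otimes\mathfrak a$. So $\CG$ is formally smooth, and its completion $G$ at $0\in\CG(\BF)$ is a one-dimensional formal group over $O_K$. The ring $O_F$ acts on $\Lie G$ through the conjugate embedding. For $u\in\Lambda_x$ we have $a_u\in G(O_K)$, and in any coordinate on $G$,
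\begin{equation}\label{eq:au}
\Int_x(u)=v(a_u).
\end{equation}

\emph{Step 2: $G$ is a disc in $Y^\circ$.}
Let $B$ be an $O_C$-algebra. The quasi-homomorphism $\theta$ acts on universal covers, and the image of $\theta(t)$ in $H(B)$ lies in $X(B)$. This defines an $O_F$-linear map $\iota:\CG(B)\to X(B)$ with $\iota(a_u)=P_u$. It restricts to a homomorphism of formal groups $G\to X$ over $O_C$, which is non-zero by \S\ref{ss:Y}. By $O_F$-linearity its derivative takes values in $\Lie_1X$. Hence $\iota$ maps the open disc $G^\rig$ to the open disc $Y^{\circ,\rig}$.

Let $K'/K$ be finite. We claim that a torsion class in $\CG(O_{K'})$ killed by $\iota$ is zero. Indeed, some $\varpi^m\theta$ is a homomorphism. The vanishing of $\iota$ says that it kills $\CE[\varpi^m](C)$. By flatness it kills $\CE[\varpi^m]$, so $\theta$ is a homomorphism.

Now $\iota$ is injective near $0$, and $\varpi^ma\to0$ for all $a\in G(O_C)$. So the kernel of $\iota$ on $G(O_C)$ is torsion. By Weierstrass preparation, a point of $G(O_C)$ with a non-zero integer multiple in $G(O_K)$ is defined over some $K'$. The claim now shows that $\iota$ is injective on $G(O_C)$. Thus $\iota$ is a power series whose only zero in the open disc is a simple zero at $0$. Let $r\ge0$ be the valuation of its linear term. The Newton polygon gives
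\begin{equation}\label{eq:disc}
v(\iota(a))=v(a)+r,\qquad \iota(G(O_C))=\{P\in Y^\circ(O_C):v(P)>r\}.
\end{equation}
With \eqref{eq:au}, this proves (1) on $\Lambda_x$.

Conversely, suppose that $h_x(u)>r$, so that $P_u=\iota(a)$ with $a\in G(O_C)$. For large $m$ we have $p^mu\in\Lambda_x$, and so $p^ma=a_{p^mu}$ by injectivity. Then $a-a_u$ is a torsion class over some $O_{K'}$, killed by $\iota$. Hence $a_u=a$ has trivial reduction, which means $u\in\Lambda_x$. This proves (1).

\emph{Step 3: the boundary of the disc.}
The idea is to join $0$ to generators of $\Lambda_x^\vee$ by affine lines in the special fibre of $\CG$.

Let $(M_0\oplus M_1,\mathbf F,\mathbf V)$ be the Dieudonn\'e module of $X_\BF$. That of $\BE$ has a basis $e,\mathbf Ve$, where $e$ has index $0$ and $\mathbf Fe=\mathbf Ve$. Put $\tau=\mathbf V^{-1}\mathbf F$. The map $u\mapsto u(e)$ identifies $\BV$ with the $\tau$-invariants in $M_0[1/p]=\BV\otimes_F\breve F$, and $\Lambda_x$ with $\BV\cap M_0$. Up to a unit, the hermitian form is the polarization pairing of $u$ with $\mathbf Vu'$, and that pairing is perfect on $M_0\times M_1$. So for any lattice $\Lambda'\subset\BV$,
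\begin{equation}\label{eq:dual}
\mathbf V^{-1}M_1\subset\breve O\Lambda'\quad\Longrightarrow\quad\Lambda'^\vee\subset\Lambda_x\quad\Longrightarrow\quad\Lambda_x^\vee\subset\Lambda'.
\end{equation}

The vectors fixed by a power of $\tau$ are dense. So $\mathbf V^{-1}M_1$ has a basis of vectors $b$ with $\tau^mb=b$, for some $m\ge1$. Over the relative Witt ring of $\BF[z^{1/p^\infty}]$, put
\[
w_b(z)=\sum_{j=0}^{m-1}\tau^j([z]b),\qquad\text{so that}\qquad \tau w_b-w_b=([z^{q^{2m}}]-[z])\,b.
\]
Let $e'=e-w_b(z)$. Then $\mathbf Fe'-\mathbf Ve'$ lies in the base change of $M_1$. Hence $M_0$, $M_1$, $e'$ and $\mathbf Ve'$ span a Dieudonn\'e module, which is an extension of that of $\BE$ by that of $X_\BF$. It is split up to isogeny by $e$. By \cite[Theorem 1.1]{ACZ} it defines a class $\alpha\in\CG(\BF[z^{1/p^\infty}])$.

For $\zeta\in\BF_{q^{2m}}$, the vector $w_b(\zeta)$ is the trace of $[\zeta]b$ for the unramified extension of $F$ of degree $m$. So it lies in $\BV$, and $\alpha(\zeta)$ is the reduction of $a_{w_b(\zeta)}$. In particular $\alpha(0)=0$. The trace form is perfect, so $b$ lies in the $\breve O$-span of these vectors. Thus the lattice $\Lambda'$ spanned by all the $w_b(\zeta)$ satisfies the hypothesis of \eqref{eq:dual}.

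The group underlying $\alpha$ is a quotient of $X_\BF\times\BE$ by a finite locally free subgroup. So $\alpha$ is defined over $\BF[z']$, where $z'$ is a $p$-power root of $z$. By formal smoothness it lifts to $\wt\alpha\in\CG(O_K\langle z'\rangle)$. Then $\iota(\wt\alpha)$ is an analytic map from the closed unit disc to $X^\rig$.

On the open unit disc this map factors through $G^\rig$, because $\alpha(0)=0$. The $\Lie_0$-component of its logarithm therefore vanishes identically. By connectedness the map takes values in $Y^{\circ,\rig}$. By \eqref{eq:disc} its values have valuation $>r$ on the open disc, hence valuation $\ge r$ on the closed disc.

At an $O_K$-point above $\zeta$, the class $\wt\alpha$ differs from $a_{w_b(\zeta)}$ by an element of $G(O_K)$. So $P_{w_b(\zeta)}$ lies in the $O_F$-module $\{P\in Y^\circ(O_C):v(P)\ge r\}$. Thus $h_x\ge r$ on $\Lambda'$, and (2) follows from \eqref{eq:dual}.
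\end{proof}

\subsection{The intersection formula}\label{ss:CM}

\begin{definition}
The point $x$ is a \emph{CM point} if $X$ is a product $X_1\times(\CE\otimes V_2)$ up to a polarized $O_F$-linear quasi-isogeny. Here $V_2$ is a hermitian space, possibly zero, and a field $E_0\supset F_0$ acts on $X_1$ by self-adjoint $F$-linear quasi-endomorphisms. We require that $X_1$ has relative height $2[E_0:F_0]$.
\end{definition}

At a CM point we have $\BV=\BV_1\oplus V_2$ and $V=V_1\oplus V_2$, where $\BV_1$ and $V_1$ are hermitian lines over $E$. They are not isomorphic, because $V$ is split and $\BV$ is not. So $E$ is a field, and $\nu$ has opposite parities on $V_1$ and $\BV_1$. For $l\in\mathbb Z$ define a function on $V_1\times\BV_1$ by
\begin{equation}\label{eq:kernel}
m_l=\frac Q{Q+1}\sum_{k\ge l}Q^k\,1_{V_1^k}\otimes1_{\BV_1^k}.
\end{equation}

\begin{theorem}\label{thm:CM}
Let $x$ be a CM point. For $u=u_1+u_2\in\BV_1\oplus V_2$ with $u_1\ne0$,
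\[
\Int_x(u)=v(\pi)\int_{V_1}m_0(y,u_1)\,1_T(y+u_2)\,dy.
\]
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to a Lubin--Tate group.}
Let $j:E\to C$ be the character of $\Lie_1X\otimes C$, and let $\bar j$ be its conjugate over $E_0$. Let $\Sigma_0$ be the set of $F$-embeddings $E\to C$. Because of the polarization, exactly one of each conjugate pair of $F_0$-embeddings occurs in $\Lie X_1\otimes C$. So the CM type of $X_1$ is
\begin{equation}\label{eq:type}
(\Sigma_0\smallsetminus\{\bar j\})\cup\{j\}.
\end{equation}
Let $\CF$ be the Lubin--Tate $O_E$-module with $[\pi](z)=\pi z+z^{Q^2}$, viewed over $O_C$ through $j$. By \S\ref{ss:Y}(1), $Y$ is isogenous to the product of $\CF$ and an \'etale group with rational Tate module $V_2t$. Choose an $E$-linear isogeny $\CF\to Y^\circ$. It identifies $\wt Y$ with $\wt\CF\oplus V_2t$, and $T_p\CF$ with $T_0t$ for an $O_E$-lattice $T_0\subset T\cap V_1$.

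Consider the line bundles $\SV(\CF)\subset\SV(X_1)$ on $\SX_E$. By \eqref{eq:type}, the inclusion has a simple zero at $\infty_\sigma$ for each $\sigma\in\Sigma_0\smallsetminus\{\bar j\}$, and no other zero. The section $u_1(t)$ of $\SV(X_1)$ has divisor $\sum_{\sigma\in\Sigma_0}\infty_\sigma$. So it is a section of $\SV(\CF)$ with divisor $\infty_{\bar j}$. For $0\ne y\in V_1$, the section $y(t)$ of $\SV(\CF)$ has divisor $\infty_j$.

The group law of $\CF$ is defined over $O_{E_0}$. Modulo $\pi$ it therefore has the endomorphism $\Pi(z)=z^Q$, which is conjugate-linear over $O_E$. Hence $\Pi(y(t))$ has divisor $\infty_{\bar j}$. The global functions on $\SX_E$ are the constants $E$, so
\begin{equation}\label{eq:Pi}
u_1(t)\in\Pi(V_1t).
\end{equation}

\emph{Step 2: the function $h_x$.}
Since $[\pi](z)\equiv z^{Q^2}$ modulo $\pi$, the set $\wt\CF$ is the maximal ideal of the tilt $O_{C^\flat}$. Let $v^\flat$ be the valuation of $C^\flat$. The maps $\Pi$ and $\pi$ multiply $v^\flat$ by $Q$ and by $Q^2$. If $v^\flat(w)<v(\pi)$, then the image of $w$ in $\CF(O_C)$ has valuation $v^\flat(w)$.

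A non-zero $\pi$-torsion point has valuation $v(\pi)/(Q^2-1)$. With \eqref{eq:chain} and \eqref{eq:Pi}, this gives
\[
v^\flat(y(t))=c\,Q^{\nu(y)},\qquad v^\flat(u_1(t))=c\,Q^{\nu(u_1)+s},\qquad c=\frac{Q^2v(\pi)}{Q^2-1}\vol(T_0),
\]
for an integer $s$. By \eqref{eq:Pi} the two exponents have opposite parities, so $s$ is even. It depends only on $X_1$ with its $E$-action and quasi-polarization, and not on $V_2$ or $T$. We will see that $s=0$.

Put $\Omega=\{y\in V_1:y+u_2\in T\}$. Then $P_u$ lies in $Y^\circ$ exactly when $\Omega$ is non-empty. Its preimages in $\CF(O_C)$ are the images of $u_1(t)-y(t)$ for $y\in\Omega/T_0$. By Weierstrass preparation, $v(P_u)$ is the sum of their valuations. After composing the isogeny with a power of $\pi$, we may assume that $v^\flat(u_1(t))<v(\pi)$. Since $v^\flat(u_1(t))\neq v^\flat(y(t))$, we obtain
\[
h_x(u)=\frac{Q^2v(\pi)}{Q^2-1}\int_\Omega Q^{\min(\nu(y),\,\nu(u_1)+s)}\,dy.
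\]
Now use $\frac{Q^2}{Q^2-1}Q^a=\frac Q{Q+1}\sum_{k\le a}Q^k$. On the dense set $u_1\ne0$ the formula becomes
\begin{equation}\label{eq:h}
h_x=\sum_{k\in\mathbb Z}c_k1_{\Gamma_k},\qquad
c_k=v(\pi)\frac Q{Q+1}Q^k\,\vol(T\cap V_1^k),\qquad
\Gamma_k=\BV_1^{k-s}\oplus T^k.
\end{equation}
Here $T^k=(T+V_1^k)\cap V_2$ is the projection of $T\cap(V_1^k\oplus V_2)$ to $V_2$. Since $T$ is self-dual, these two descriptions and \eqref{eq:chain} give $(T^k)^\vee=T^{-1-k}$.

\emph{Step 3: the constants $r$ and $s$.}
Let $r$ be as in Proposition \ref{prop:compare}. It is positive, because $h_x>0$ on $\BV_1$ and $\Lambda_x$ is bounded. Put $r_k=\sum_{l<k}c_l$. These numbers increase strictly from $0$ to $\infty$, so there is a $k$ with $r_k\le r<r_{k+1}$. By \eqref{eq:h}, $\Lambda_x=\Gamma_k$. The set $\{h_x\ge r\}$ is $\Gamma_{k-1}$ if $r=r_k$, and $\Gamma_k$ otherwise. As $\BV$ is non-split, $\Lambda_x\subsetneq\Lambda_x^\vee$. So Proposition \ref{prop:compare}(2) forces
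\begin{equation}\label{eq:middle}
r=r_k,\qquad\Gamma_k\subsetneq\Gamma_k^\vee\subset\Gamma_{k-1}.
\end{equation}

In a hermitian line, $W^a\subset W^{a'}$ implies $a\ge a'-1$. So $W^l\subset(W^l)^\vee\subset W^{l-1}$ implies $l\in\{-1,0\}$. The first summand in \eqref{eq:middle} therefore gives $k-s\in\{-1,0\}$.

To find $s$, we apply this to an auxiliary CM point with the same $X_1$. Take for $V_2$ a copy of $V_1$ with the negated form. For $N\ge|s|+1$, take the self-dual lattice
\[
T=\{(y,y')\in V_1^{-1-N}\times V_1^{-1-N}:y-y'\in V_1^N\}.
\]
After enlarging $K$, it is the Tate lattice of a principally polarized group isogenous to $X_1\times(\CE\otimes V_2)$. With any framing, this is a CM point of $\CN_{2[E_0:F_0]}$. Here $T^l=V_1^l$ for $|l|\le N$, and in particular for $l=k$. So the second summand in \eqref{eq:middle} gives $k\in\{-1,0\}$ as well. Hence $|s|\le1$, and $s=0$ because it is even.

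Return to the given point. Now $k\in\{-1,0\}$ and $\Gamma_k^\vee=\Gamma_{-1-k}$. The strict inclusion in \eqref{eq:middle} excludes $k=-1$. So $r=r_0$, and Proposition \ref{prop:compare}(1) gives $\Int_x=\sum_{k\ge0}c_k1_{\Gamma_k}$. This is the stated formula.
\end{proof}

\section{Decomposition of twisted fixed cycles}\label{s:decomp}

In this section we split $\Int$ into a vertical and a horizontal part. Let $A$ be unimodular and self-adjoint, with separable characteristic polynomial. Put $R=O[A]$ and $E_0=F_0[A]=\prod_iE_{0,i}$. Let $f_i$ be the residue degree of the field $E_{0,i}$ over $F_0$.

For a hermitian line $W=\bigoplus W_i$ over $E$ and an inert index $i$, let $W^{(i)}$ be obtained by replacing $W_i$ with the other hermitian line. Then $\epsilon(W^{(i)})=-\epsilon(W)$. Note that
\begin{equation}\label{eq:finite}
\text{the $A$-stable vertex lattices in $W$ form finitely many $E^1$-orbits.}
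\end{equation}
Indeed, such a lattice has bounded index in its $O_E$-span $O_Ey$. The vertex condition then confines $\langle y,y\rangle$ to a compact subset of $E_0^\times$, which leaves finitely many $O_Ey$ modulo $E^1$.

For the rest of the section, $A$ acts on $\BV$ and $Z=Z(A)$. Thus $\BV$ is a hermitian line over $E$, and $E^1$ acts on $Z$.

\subsection{The horizontal points}

\begin{proposition}\label{prop:points}
\begin{enumerate}
\item The formal scheme $Z$ is $\varpi$-adic, and its generic fibre is \'etale over $\breve F$.
\item The points of $Z(O_C)$ correspond bijectively to the following triples: an inert index $i$, an $F_0$-embedding $E_{0,i}\to C$, and a self-dual $A$-stable lattice $T\subset\BV^{(i)}$. Such a point is a CM point for the field $E_{0,i}$, with $V_2=\bigoplus_{l\ne i}\BV_l$ and Tate lattice $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $Z$ were not $\varpi$-adic, some map $\Spf\BF[[z]]\to Z$ would not factor through $\CN_\red$. Let $X$ be the corresponding $p$-divisible group over $\BF[[z]]$. Up to isogeny, the idempotents of $E$ split $X$ into factors. Each factor has an action of a field whose degree equals its height, so all its fibres are isoclinic. Their slope is fixed by the dimension and the height, so it is the slope of $\BX$. Thus $X$ is isoclinic.

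An isoclinic $p$-divisible group over a strictly henselian reduced local $\BF$-algebra is isogenous to a constant one \cite[Proposition 3.3]{OZ}. By rigidity, the framing of $X$ is then defined over the reduced scheme $\Spec\BF[[z]]$. So the map factors through $\CN_\red$, a contradiction.

The period map $\CN^\rig\to\mathbb P^{n-1}$ records $\Lie_1X[1/p]$ as a quotient of the index $1$ part of the isocrystal of $\BX$. It is \'etale \cite[Proposition 5.17]{RZ}. It maps $Z^\rig$ to the fixed scheme of $A$, which consists of $n$ reduced points. This proves (1).

(2) These $n$ points are indexed by the $F_0$-algebra maps $E_0\to C$. Let $x$ lie above one that factors through $E_{0,i}$. By Grothendieck--Messing theory, a quasi-homomorphism of special fibres lifts up to isogeny over $O_K$ exactly when it respects the Hodge filtrations. So all elements of $V_2=\bigoplus_{l\neq i}\BV_l$ lift, and $x$ is a CM point. By \S\ref{ss:CM}, the index $i$ is inert and $V\cong\BV^{(i)}$. By the same criterion, the points with the same period as $x$ are those to which the identity of $\BX$ lifts as a quasi-isogeny from $X$. Those in $Z$ correspond bijectively to the self-dual $A$-stable lattices in $V$.

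It remains to construct a point with a given period, when $i$ is inert and $\BV^{(i)}$ contains such a lattice. Every $p$-adic CM type is realized by a $p$-divisible group over some $O_K$, with an action of the maximal order \cite[\S3.7]{CCO}. Let $X_1$ realize the type \eqref{eq:type} for $E_i$. Its special fibre is isoclinic, with the height and slope of the $i$-th factor of $\BX$. By the Skolem--Noether theorem, $X'=X_1\times(\CE\otimes V_2)$ has an $E$-linear framing $\rho$ by $\BX$. The polarization $\rho^*\lambda_\BX$ respects the Hodge filtration, so it lifts up to isogeny.

The signatures of $X'$ and $\BX$ agree, so $\rho$ has the same index on both parts of the Dieudonn\'e module. Thus $\rho$ has even relative height, and $\rho^*\lambda_\BX$ has relative height divisible by $4$. This says that the space $V$ of $X'$ is split, so $V\cong\BV^{(i)}$. A self-dual $A$-stable lattice in it gives the required point.
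\end{proof}

\subsection{The decomposition formula}

For inert $i$ and a lattice $T\subset V=\BV^{(i)}$, define a function of $u=u_i+u^i\in\BV_i\oplus\bigoplus_{l\neq i}\BV_l$ by
\[
\CK_iT(u)=\int_{V_i}m_0(y,u_i)\,1_T(y+u^i)\,dy.
\]
Here $m_0$ is the kernel \eqref{eq:kernel} for the field $E_{0,i}$.

\begin{proposition}\label{prop:decomp}
There is a Schwartz function $\phi$ on $\BV$ with $\wh\phi=-\phi$ such that, for all cyclic $u$,
\[
\Int(A,u)=\int_{E^1}\phi(eu)\,de+\sum_{i\ \mathrm{inert}}f_i\sum_T\CK_iT(u).
\]
The inner sum runs over the self-dual $A$-stable lattices $T\subset\BV^{(i)}$.
\end{proposition}

\begin{proof}
For a coherent graded $\Sym\CT^\vee$-module $\CM$ on $Z$, put
\[
\chi_u(\CM)=\chi\bigl(\wedge^\bullet\CT^\vee\otimes\CM\otimes[\CO(-\CZ(u))\to\CO]\bigr).
\]
This is additive in $\CM$, and it depends only on a quasi-compact neighbourhood of $Z(A,u)$. Let $I$ be the ideal of $Z$ in $\CN$, and take $\CM=\gr_I\CO_\CN$. By Proposition \ref{prop:cone}(1), $\Int(A,u)=\chi_u(\CM)$. Let $\CM'\subset\CM$ be the $\varpi$-power torsion.

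\emph{The horizontal part.} By Proposition \ref{prop:points}(1), $\CM/\CM'$ lives on a disjoint union of finite flat $\breve O$-schemes. After inverting $\varpi$, the ideal $I$ defines reduced points in a smooth space of dimension $n-1$. So $\CM[1/\varpi]=\Sym\CT^\vee[1/\varpi]$, and its Koszul complex resolves $\CO_Z[1/\varpi]$.

Suppose that an endomorphism of a finite $\breve O$-module becomes invertible over $\breve F$. Then the length of its cokernel minus the length of its kernel is the valuation of its determinant. Hence
\[
\chi_u(\CM/\CM')=\sum_{x\in Z(O_C)}\Int_x(u).
\]
Since $[E_{0,i}:F_0]\,v(\pi_i)=f_i$, Proposition \ref{prop:points}(2) and Theorem \ref{thm:CM} identify this with the second term of the formula.

\emph{The vertical part.} We may replace $\CM'$ by $\bigoplus_a\varpi^a\CM'/\varpi^{a+1}\CM'$. This is a coherent sheaf on the total space of the rank $n-1$ bundle $\CT$ over the scheme $Z_\BF$. Its support has dimension at most $\dim\CN=n$. Let $\sum_\alpha n_\alpha[C_\alpha]$ be its $n$-dimensional cycle, which is locally finite and $E^1$-invariant.

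Each $C_\alpha$ lies over a projective variety $Z_\alpha\subset\CN_\red$, its image. Intersecting $C_\alpha$ with the zero section gives a class $D_\alpha\in\mathrm{CH}_1(Z_\alpha)$. Filter the sheaf by structure sheaves of subvarieties, and apply Riemann--Roch \cite[Theorem 18.3]{Ful}. Subvarieties of dimension less than $n$ contribute zero, and we get
\[
\chi_u(\CM')=\sum_\alpha n_\alpha\deg\CO(\CZ(u))|_{D_\alpha}.
\]

Choose a discrete torsion-free cocompact subgroup $\Delta\subset E^1$. The lattice $\Lambda_x$ is $A$-stable for $x\in Z(\BF)$. So by \eqref{eq:finite}, $Z$ is covered by the $\Delta$-translates of a quasi-compact set, and $\Delta$ has finitely many orbits on the indices $\alpha$. It acts freely, because the stabilizer of $\alpha$ permutes the finitely many lattices $\Lambda_x$ with $x\in Z_\alpha(\BF)$.

Thus $\chi_u(\CM')=\sum_{e\in\Delta}\phi(eu)$, where $\phi$ is the sum over a set of representatives $\alpha$. By Theorem \ref{thm:vertical}, $\phi$ is a Schwartz function with $\wh\phi=-\phi$. Since $\chi_u(\CM')$ is $E^1$-invariant in $u$, we may average over $E^1/\Delta$ and rescale $\phi$.
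\end{proof}

\section{Functional equations and the proof of the twisted AFL}\label{s:proof}

In this section we prove Theorem \ref{thm:lattice}. We fix the separable characteristic polynomial of $A$, hence $R\subset E_0$, and we let the hermitian line $W$ vary.

\subsection{An uncertainty principle}

Up to isomorphism, pairs with this characteristic polynomial are classified by $\xi=\langle u,u\rangle\in E_0^\times$, and $(u,u)=\tr\xi$. So our five invariants are functions on $E_0^\times$.

For $b\in E_0^\times$ write $v(b)=v(\mathrm N_{E_0/F_0}b)=\sum_if_i\ord_i(b_i)$. For a lattice $\Lambda\subset E_0$, let $\Lambda^*$ be its dual under the trace form. Normalize the measure on $E_0$ by $\vol(R^*)=1$.

\begin{definition}
For an integrable function $\Psi$ on $E_0$, put
\[
\Psi^\natural(b)=\int_{E_0}\Psi(\xi)\,\psi(\tr b\xi)\,d\xi,\qquad
\delta\Psi(b)=\Psi^\natural(b)-(-q)^{v(b)}\Psi^\natural(-1/b).
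\]
The function $\delta\Psi$ on $E_0^\times$ is the \emph{defect} of $\Psi$.
\end{definition}

\begin{proposition}\label{prop:uncertainty}
Let $\Psi$ be integrable, and locally constant on $E_0^\times$. Suppose that $\delta\Psi=0$, and that $\Psi(\xi)=0$ whenever $\tr\xi\notin\varpi O$. Then $\Psi=0$ on $E_0^\times$.
\end{proposition}

\begin{proof}
The bounded function $\Psi^\natural$ is invariant under translation by $\varpi^{-1}O$. For $\beta\in C$ and $k\ge1$, the set of $c\in\varpi^{-1}O$ with $v(\beta+c)>k-2$ has relative measure at most $q^{-k}$. So the mean of $v(\beta+c)$ is at most $-1+\frac1{q-1}$, which is negative.

Apply this to the $n$ eigenvalues $\beta$ of an element $b\in E_0$. We find $c\in\varpi^{-1}O$ with $b+c\in E_0^\times$ and $v(b+c)\le-1$. Hence
\[
|\Psi^\natural(b)|=|\Psi^\natural(b+c)|\le q^{-1}\sup|\Psi^\natural|.
\]
Thus $\Psi^\natural=0$.
\end{proof}

\subsection{Gaussians on hermitian lines}

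On a hermitian line $W$, put $\psi_b(y)=\psi((by,y))$ for $b\in E_0^\times$. Weil's formula \cite{Wei} for the Fourier transform of a Gaussian reads
\begin{equation}\label{eq:Weil}
\wh{\psi_b}=\gamma_b\,\psi_{-1/b},\qquad\gamma_b=\epsilon(W)(-q)^{v(b)}.
\end{equation}

Let $\phi$ be an integrable function on $W$ with bounded support, locally constant on the set of cyclic vectors. Put $\phi_*(\xi)=\int_{E^1}\phi(eu)\,de$ if $\xi=\langle u,u\rangle$, and $\phi_*(\xi)=0$ if $W$ does not represent $\xi$. This function is integrable, and locally constant on $E_0^\times$. For a suitable Haar measure on $E^1$ we have $\phi_*^\natural(b)=\int_W\phi\,\psi_b$. Rescaling the form shows that one measure works for all $W$. By \eqref{eq:Weil} and Parseval's formula,
\begin{equation}\label{eq:eigen}
\delta\phi_*=0\quad\text{if $\phi$ is a Schwartz function with }\wh\phi=\epsilon(W)\phi.
\end{equation}

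The horizontal terms need the following variant of \eqref{eq:Weil}.

\begin{proposition}\label{prop:J}
Suppose that $E_0$ is a field, and let $W$ be a hermitian line. In the inert case, let $W'$ be the other line, and let $m_0$ be the kernel \eqref{eq:kernel} on $W\times W'$. Put
\[
J_b(y)=\int_{W'}m_0(y,u)\,\psi_b(u)\,du-\tfrac12\nu(y)\psi_b(y),
\]
omitting the integral in the split case. Then, as distributions on $W$,
\[
\wh{J_b}=\gamma_b\bigl(J_{-1/b}+\ord(b)\,\psi_{-1/b}\bigr).
\]
\end{proposition}

\begin{proof}
Put $\beta=\ord b$. Let $M\subset W$ be an $O_E$-lattice with $M^\vee\subset bM$. Averaging over $b^{-1}M^\vee$ shows that $\psi_b$ has integral zero on every non-trivial coset of $M$. Completing the square, we get for every $M$-invariant function $\kappa$
\begin{equation}\label{eq:phase}
\wh{\kappa\psi_b}(y)=\gamma_b\,\kappa(-y/b)\,\psi_{-1/b}(y).
\end{equation}
The same formula holds for locally integrable $\kappa$ when $M=M^\perp$ is an $E$-stable subspace, as one sees by integrating along $M$ first.

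In the split case, write $y=(y',y'')$ with $\langle y,y\rangle=y'y''$. Apply \eqref{eq:phase} to $\kappa=\ord y'$ and to $\kappa=\ord y''$. This gives $\wh{\nu\psi_b}=\gamma_b(\nu-2\beta)\psi_{-1/b}$, as required.

In the inert case, write $J_b=J_b'+J_b''$. Here $J_b'$ is defined like $J_b$, with $m_{-\beta}$ in place of $m_0$. On the support of $m_{-\beta}$ we have $\psi_b(y)=\psi_b(u)=1$. By \eqref{eq:chain}, $\frac Q{Q+1}Q^k\vol(W'^k)$ equals $\frac1{Q+1}$ if $k\equiv\nu(y)$ modulo $2$, and $\frac Q{Q+1}$ otherwise. Summing over $-\beta\le k\le\nu(y)$ gives
\[
J_b'=\Bigl(\eta(\nu+\beta)+\frac\beta2\Bigr)\psi_b,\qquad
\eta(a)=\begin{cases}-a/2&a\le-1,\\ 1/2&a\ge-1\text{ odd},\\ 1/(Q+1)&a\ge0\text{ even}.\end{cases}
\]
The parity of $\nu$ is constant on $W$. So $\eta(\nu+\beta)$ is invariant under $M=W^{-1-\beta}$, and $M^\vee=W^\beta\subset bM$. By \eqref{eq:phase},
\[
\wh{J_b'}=\gamma_b\Bigl(\eta(\nu-\beta)+\frac\beta2\Bigr)\psi_{-1/b}=\gamma_b\bigl(J'_{-1/b}+\beta\psi_{-1/b}\bigr).
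\]

The remainder is $J_b''(y)=\int\mu_\beta(y,u)\psi_b(u)\,du$, where $\mu_\beta=m_0-m_{-\beta}$ is a Schwartz function. By \eqref{eq:chain}, the Fourier transform on $W\times W'$ exchanges the terms of index $k$ and $-1-k$ in \eqref{eq:kernel}. Hence $\wh{\mu_\beta}=-\mu_{-\beta}$. On $W'$ the constant in \eqref{eq:Weil} is $-\gamma_b$. The two signs cancel, and Parseval's formula gives $\wh{J_b''}=\gamma_bJ''_{-1/b}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
We use induction on $n$. By Proposition \ref{prop:perturb}, with $c\in\varpi O$, it suffices to treat pairs with a fixed separable characteristic polynomial. By Proposition \ref{prop:induction}, the two functions
\[
S_0-U,\qquad S_1+\Int-\tfrac12\val\cdot U
\]
vanish when $\tr\xi\notin\varpi O$. The formulas below show that they are integrable, and locally constant on $E_0^\times$. By Proposition \ref{prop:uncertainty}, it remains to show that their defects vanish.

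\emph{The analytic side.} Identify $W_0$ with $E_0$ so that $u=1$. Then $u\in\Lambda^\vee$ means $\xi\in\Lambda^*$. So for $k=0,1$,
\[
S_k=\sum_{\Lambda\ni1}(-1)^{\ell(\Lambda)}\ell(\Lambda)^k\,1_{\Lambda^*},\qquad
S_k^\natural(b)=\sum_{\Lambda\ni1,\,b}(-q)^{-\ell(\Lambda)}\ell(\Lambda)^k,
\]
where $\Lambda$ runs over $R$-lattices in $E_0$. Each such lattice has bounded index in a fractional ideal of $O_{E_0}$. So the number of terms with given $\ell$ grows polynomially, and the first sum converges in $L^1$.

Multiplication by $b$ maps the lattices containing $1$ and $1/b$ bijectively to those containing $b$ and $1$. It lowers $\ell$ by $v(b)$. Hence
\begin{equation}\label{eq:analytic}
\delta S_0=0,\qquad\delta S_1(b)=-v(b)\,S_0^\natural(b).
\end{equation}

\emph{The unitary side.} Let $T$ run over representatives of the $E^1$-orbits of self-dual $A$-stable lattices, in all hermitian lines up to isomorphism. There are finitely many by \eqref{eq:finite}. Let $w_T$ be the inverse of the volume of the stabilizer of $T$. Then $U=\sum_Tw_T(1_T)_*$, and $\delta U=0$ by \eqref{eq:eigen}. With \eqref{eq:analytic}, this proves $S_0=U$.

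\emph{The geometric side.} Apply Proposition \ref{prop:decomp} to each non-split hermitian line. The vertical terms have defect zero by \eqref{eq:eigen}. The function $\val$ differs from $\sum_if_i\nu_i$ by a constant. So, up to functions of defect zero,
\[
\Int-\tfrac12\val\cdot U=\sum_if_i\sum_Tw_T\Psi_{i,T},\qquad
\Psi_{i,T}=(\CK_iT)_*-\tfrac12(\nu_i1_T)_*.
\]
Here $\CK_iT=0$ if $i$ is not inert. By the definition of $J_b$,
\[
\Psi_{i,T}^\natural(b)=\int_TJ_{b_i}(y_i)\prod_{l\ne i}\psi_{b_l}(y_l)\,dy.
\]
The lattice $T$ is self-dual, so $\wh{1_T}=1_T$ and the ambient space is split. Parseval's formula, \eqref{eq:Weil} and Proposition \ref{prop:J} give $\delta\Psi_{i,T}(b)=\ord_i(b_i)\int_T\psi_b$. Summing over $i$ and $T$, we obtain
\[
\delta\bigl(\Int-\tfrac12\val\cdot U\bigr)(b)=v(b)\,U^\natural(b).
\]
Since $S_0=U$, this cancels the defect of $S_1$ in \eqref{eq:analytic}. This proves Theorem \ref{thm:lattice}, and with it Theorem \ref{thm:main}.
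\end{proof}

\end{document}
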